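\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\newtheorem{corollaryintro}[theoremintro]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\D}{\mathcal{D}}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
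\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\title{\textbf{\large DERIVED INVARIANCE OF RATIONAL SINGULARITIES\\ AND OF LOG CANONICAL THRESHOLDS}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that if two proper varieties in characteristic zero have equivalent derived categories, and one of them has rational singularities, then so does the other. We also prove that the log canonical thresholds of pluricanonical and pluri-anticanonical divisors are derived invariants. Normality, on the other hand, is not a derived invariant, even for projective surfaces.
\end{abstract}

\tableofcontents

\section{Introduction}

Two proper varieties $X$ and $Y$ over an algebraically closed field $k$ are \emph{Fourier--Mukai partners} if there is a $k$-linear exact equivalence $\Perf(X)\simeq\Perf(Y)$, or equivalently $\D^b_{\mathrm{coh}}(X)\simeq\D^b_{\mathrm{coh}}(Y)$. This paper is about the problem of deciding which classes of singularities pass from a variety to its partners.

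Smoothness does, because it amounts to the equality $\Perf(X)=\D^b_{\mathrm{coh}}(X)$. Hern\'andez Ruip\'erez--L\'opez Mart\'in--Sancho de Salas \cite{HLS09} proved the same for the Cohen--Macaulay and Gorenstein properties; see also Lank \cite{Lan26} for the dimension. These three properties can be read off from the dualising complex, hence from the Serre functor. The singularities of birational geometry are defined by comparison with a resolution, and an equivalence need not lift to resolutions, or even induce a birational map. For instance, rationality of the singularities of $X$ means that pullback embeds $\Perf(X)$ into the derived category of a resolution, but Kuznetsov--Lunts \cite{KL15} showed that $\Perf(X)$ embeds into some smooth category whatever the singularities are.

To our knowledge, the derived invariance of rational singularities has remained open, apart from special situations such as Gorenstein varieties with ample or anti-ample canonical bundle, where the category determines the variety \cite{BO01,Bal11}. Recent comparisons of singular partners impose the condition on both varieties \cite[Theorem~1.1]{Kon26}. Our main result settles this problem.

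\begin{theoremintro}[Rational singularities; see Corollary~\ref{cor:rational}]\label{thm:A}
Let $X$ and $Y$ be Fourier--Mukai partners in characteristic zero. Then $X$ has rational singularities if and only if $Y$ has rational singularities.
\end{theoremintro}

There is no assumption on the dimension, on the singular loci, or on the canonical sheaves, and the varieties need not be projective. We in fact prove a local statement, valid in every characteristic provided that $Y$ has a resolution (Theorem~\ref{thm:local}). For the singularities of the minimal model program, we obtain the following.

\begin{corollaryintro}[Canonical and klt singularities; see Corollary~\ref{cor:klt}]\label{cor:B}
Let $X$ and $Y$ be Fourier--Mukai partners in characteristic zero. If $Y$ is canonical (resp.\ klt) and is Gorenstein away from finitely many points, then $X$ is canonical (resp.\ klt). In particular, every partner of a canonical threefold is canonical.
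\end{corollaryintro}

We do not know whether the finiteness assumption in Corollary~\ref{cor:B} can be removed.

Rational singularities are normal, so one might try to begin the proof of Theorem~\ref{thm:A} by transporting normality. This is not possible.

\begin{theoremintro}[Normality; see Theorem~\ref{thm:normal}]\label{thm:C}
In characteristic zero, there exist projective Gorenstein surfaces $X$ and $Y$ which are Fourier--Mukai partners, and such that $X$ is normal while $Y$ is singular along a curve.
\end{theoremintro}

The equivalence in Theorem~\ref{thm:C} is a determinantal flop, of the type studied by Van den Bergh \cite{VdB04} and Jiang--Leung \cite{JL22}. Our contribution there is only the choice of the matrix.

The proof of Theorem~\ref{thm:A} also applies to pairs, where it gives information even on smooth varieties. By an argument of Orlov \cite{Orl03}, an equivalence between Gorenstein varieties induces isomorphisms
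$$H^0(X,\omega_X^{\otimes m})\xrightarrow{\ \cong\ }H^0(Y,\omega_Y^{\otimes m}),\qquad \sigma\longmapsto\sigma',$$
for all $m\in\Z$. These isomorphisms preserve the singularities of divisors in the following sense.

\begin{theoremintro}[Log canonical thresholds; see Theorem~\ref{thm:pairs} and Corollary~\ref{cor:lct}]\label{thm:D}
Let $X$ and $Y$ be Fourier--Mukai partners in characteristic zero, one of which has canonical Gorenstein singularities (e.g., is smooth). Then for every $m\in\Z$ and every nonzero $\sigma\in H^0(X,\omega_X^{\otimes m})$,
$$\operatorname{lct}(X,\dv\sigma)=\operatorname{lct}(Y,\dv\sigma').$$
Moreover, $X$ is of Calabi--Yau type if and only if $Y$ is.
\end{theoremintro}

The proofs have three steps. First, we write a rational top form $\eta$ on $X$ as a trace on $Y$. This trace involves the image $E$ of the generic point of $X$, its Kodaira--Spencer classes, and a map $f_\eta:E\to E\otimes\omega_Y$ (Proposition~\ref{prop:trace}). Second, we show that such a trace, on a smooth variety, has no pole along a given valuation if the eigenvalues of the map are integral (Proposition~\ref{prop:integral}). Third, we show that the eigenvalues of $f_\eta$ have the same size as $\eta$ (Proposition~\ref{prop:eigen}). Working with eigenvalues lets us avoid the pullback of the kernel to a product of resolutions, which is usually unbounded.

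Several ingredients have classical sources. The construction of forms by traces goes back to Mumford \cite{Mum68} and Mukai \cite{Muk84}, and was developed by Kuznetsov--Markushevich \cite{KM09}. The second step uses the spectral construction \cite{BNR89}, as in the properness of the Hitchin map \cite{Nit91}. The third step refines Kawamata's comparison of canonical classes on the support of a kernel \cite{Kaw02}.

\subsection*{Notation}

The field $k$ is algebraically closed, of arbitrary characteristic unless stated otherwise. A \emph{variety} is an integral separated $k$-scheme of finite type. For a $k$-scheme $Z$ and a $k$-algebra $A$, we write $Z_A=Z\times_k\Spec A$, and we omit pullbacks along $Z_A\to Z$ from the notation. We write $\D(Z)$ for the derived category of complexes with quasi-coherent cohomology. Pullbacks, pushforwards and tensor products are derived, unless we say otherwise.

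For a proper variety $Z$ of dimension $d$, we denote by $\omega_Z^\bullet$ its dualising complex, by $\int_Z:H^0(Z,\omega^\bullet_Z)\xrightarrow{\cong}k$ its trace, and by $\omega_Z=\mathcal{H}^{-d}(\omega_Z^\bullet)$ its canonical sheaf. This sheaf is torsionfree, and we regard its sections as elements of $\Omega^d_{k(Z)/k}$. We use Grothendieck duality \cite{Har66} freely.

A \emph{geometric valuation ring} is a valuation ring $R\supseteq k$ whose fraction field $L$ is algebraically closed. If $Z$ is proper and $z\in Z(L)$, we denote by $z_R\in Z(R)$ the unique extension of $z$. The \emph{centre} of $z$ is the image of the closed point under $z_R$. If $\sigma$ is a section of a line bundle on $Z$, then $\ord_z(\sigma)$ is the valuation of $z_R^*\sigma$ in any trivialisation over $R$. It is $+\infty$ if $z^*\sigma=0$.

\section{Top forms as traces}\label{sec:traces}

In this section, we express the rational top forms of a variety as traces on a Fourier--Mukai partner (Proposition~\ref{prop:trace}).

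\subsection{Kernels and dualising complexes}

In this subsection, we fix a kernel and record its compatibility with dualising complexes. This material is essentially known; compare \cite{HLS09,Bal11}.

\begin{notation}[The kernel]\label{not:kernel}
Until the end of Section~\ref{subsec:pairs}, $X$ and $Y$ are Fourier--Mukai partners, and $p$ and $q$ are the projections from $X\times Y$ to $X$ and $Y$. We use the following three results.
\begin{enumerate}
\item The category $\Perf(X)$ has a unique dg enhancement \cite[Theorem~B]{CNS22}.
\item Continuous $k$-linear dg functors $\D(X)\to\D(Y)$ correspond to objects of $\D(X\times Y)$ \cite[Theorem~8.9]{Toe07}.
\item As $X$ is proper, the functors sending $\Perf(X)$ into $\D^b_{\mathrm{coh}}(Y)$ correspond to objects of $\D^b_{\mathrm{coh}}(X\times Y)$ \cite[Theorem~1.1.3]{BNP17}.
\end{enumerate}
They provide $K\in\D^b_{\mathrm{coh}}(X\times Y)$ and $K'\in\D^b_{\mathrm{coh}}(Y\times X)$ whose convolutions $K'\circ K$ and $K\circ K'$ are the structure sheaves of the diagonals. We fix such kernels. For every field extension $F/k$, the functor
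$$\Phi_F=q_*(K\otimes p^*-):\D(X_F)\longrightarrow\D(Y_F)$$
is then an equivalence. It preserves perfect complexes, as these are the compact objects. We write $\Phi=\Phi_k$.
\end{notation}

\begin{lemma}\label{lem:theta}
There is an isomorphism $\theta:K\otimes p^*\omega_X^\bullet\xrightarrow{\ \sim\ }K\otimes q^*\omega_Y^\bullet$ in $\D(X\times Y)$.
\end{lemma}

\begin{proof}
Write $\delta$ for the diagonal embeddings. For $A\in\D(X\times Y)$ and $B\in\D(Y\times X)$, base change and the projection formula identify both $R\Gamma(Y,\delta^*(A\circ B))$ and $R\Gamma(X,\delta^*(B\circ A))$ with $R\Gamma(X\times Y,A\otimes B)$. The equivalence
$$\Psi:\D(X\times X)\longrightarrow\D(Y\times Y),\qquad C\longmapsto K\circ C\circ K',$$
therefore satisfies $H^0(Y,\delta^*\Psi(C))\cong H^0(X,\delta^*C)$, naturally in $C$. By Grothendieck duality, the functor $C\mapsto H^0(X,\delta^*C)^\vee$ is represented by $\delta_*\omega_X^\bullet$, and similarly on $Y$. The Yoneda lemma gives $\Psi(\delta_*\omega_X^\bullet)\cong\delta_*\omega_Y^\bullet$, and convolution with $K$ gives $\theta$.
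\end{proof}

We fix $\theta$ from now on.

\begin{lemma}\label{lem:local}
The varieties $X$ and $Y$ have the same dimension $d$. If a point of $\Supp K$ has images $x\in X$ and $y\in Y$, then $X$ is Cohen--Macaulay (resp.\ Gorenstein) at $x$ if and only if $Y$ is Cohen--Macaulay (resp.\ Gorenstein) at $y$.
\end{lemma}

\begin{proof}
For a bounded coherent complex $M$ and a point $z$, put
$$P(M,z)=\sum_i\dim_{k(z)}H^{-i}(M\otimes k(z))\,t^i\in\Z((t)).$$
Let $z\in\Supp K$ have images $x$ and $y$. Then $P(K,z)\neq0$ by Nakayama's lemma, and $\theta$ gives $P(K,z)P(\omega_X^\bullet,x)=P(K,z)P(\omega_Y^\bullet,y)$. Hence $P(\omega_X^\bullet,x)=P(\omega_Y^\bullet,y)$.

Take for $x$ a smooth closed point. It lies under $\Supp K$, because $\Phi(k(x))\ne0$. Then $P(\omega_Y^\bullet,y)=t^{\dim X}$, so on a nonempty open subset of $Y$ the complex $\omega_Y^\bullet$ is a line bundle in degree $-\dim X$. This proves that $\dim X=\dim Y$. Finally, a variety of dimension $d$ is Cohen--Macaulay at a point if and only if the series of its dualising complex has order $d$, and Gorenstein if and only if this series is $t^d$.
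\end{proof}

\begin{construction}[Pluricanonical sections]\label{con:pluri}
Assume that $X$ and $Y$ are Gorenstein. The powers of $\theta$ are isomorphisms $\theta^m:K\otimes p^*\omega_X^{\otimes m}\to K\otimes q^*\omega_Y^{\otimes m}$ for $m\in\Z$. Convolution with $K$ is an equivalence, so the map
$$H^0(X,\omega_X^{\otimes m})=\Hom(\delta_*\OO_X,\delta_*\omega_X^{\otimes m})\longrightarrow\Hom(K,K\otimes p^*\omega_X^{\otimes m}),\qquad\sigma\longmapsto1\otimes\sigma,$$
is bijective, and similarly for $Y$. We define the isomorphism $\sigma\mapsto\sigma'$ from $H^0(X,\omega_X^{\otimes m})$ to $H^0(Y,\omega_Y^{\otimes m})$ by the equation $\theta^m\circ(1\otimes\sigma)=1\otimes\sigma'$.
\end{construction}

\subsection{The trace formula}

In this subsection, we attach a trace to a perfect complex with an $\omega$-valued endomorphism, and compute it for the generic fibre of $K$.

Let $Z$ be a proper variety, $F/k$ be a field extension, and $P$ be a perfect complex on $Z_F$. A map $\alpha:P\to P\otimes\omega_Z^\bullet$ has a trace in $H^0(Z_F,\omega_Z^\bullet)$, whose image under $\int_Z$ we denote by $\Tr_Z(\alpha)\in F$. This construction commutes with extensions of $F$. For maps $u:P\to P'$ and $\beta:P'\to P\otimes\omega_Z^\bullet$ with $P'$ perfect, we have
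\begin{equation}\label{eq:cyclic}
\Tr_Z(\beta\circ u)=\Tr_Z((u\otimes1)\circ\beta),
\end{equation}
and this pairing between $u$ and $\beta$ is the perfect pairing of Serre duality.

\begin{construction}[Kodaira--Spencer classes]
Let $Z$ be a variety, $A$ be a $k$-algebra, and $\partial\in\Der_k(A)$. Put $A[\varepsilon]=A[T]/(T^2)$, and let $s,t:Z_{A[\varepsilon]}\to Z_A$ be the flat morphisms induced by $a\mapsto a+\varepsilon\partial(a)$ and by $a\mapsto a$. Given $M\in\D(Z_A)$, tensor $s^*M$ with the sequence $0\to A\to A[\varepsilon]\to A\to0$ and apply $t_*$. This gives a triangle
$$M\longrightarrow t_*s^*M\longrightarrow M\xrightarrow{\ \kappa_\partial\ }M[1].$$
For a tuple $\underline{\partial}=(\partial_1,\dots,\partial_d)$, we denote by $\kappa_{\underline\partial}\in\Ext^d(M,M)$ the product $\kappa_{\partial_1}\cdots\kappa_{\partial_d}$.
\end{construction}

\begin{lemma}\label{lem:KS}
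The classes $\kappa_\partial$ are compatible with pullback along morphisms of varieties, with base change along maps of $k$-algebras commuting with the derivations, and with the functors $\Phi_F$.
\end{lemma}

\begin{proof}
Each of these functors commutes with $s^*$, with $t_*$, and with tensoring by $0\to A\to A[\varepsilon]\to A\to0$, by flat base change and the projection formula. For $\Phi_F$, one uses that $K$ is defined over $k$, so that its pullbacks along $s$ and $t$ agree.
\end{proof}

\begin{definition}[Higgs complexes]
Let $Z$ be a proper variety of dimension $d$, and $F/k$ be a field extension. A \emph{Higgs complex} on $Z_F$ is a pair $(E,f)$, where $E\in\Perf(Z_F)$ is supported over the Gorenstein locus of $Z$, and $f:E\to E\otimes\omega_Z$ is a map in $\D(Z_F)$. Then $E\otimes\omega_Z[d]=E\otimes\omega_Z^\bullet$, and for $\underline\partial\in\Der_k(F)^d$ we put
$$\tau_Z(E,f;\underline\partial)=\Tr_Z\big(f[d]\circ\kappa_{\underline\partial}\big)\in F.$$
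\end{definition}

\begin{lemma}\label{lem:pullback}
Let $\pi:Z\to Y$ be a generically \'etale morphism of degree $n$ from a smooth proper variety. Let $U\subseteq Y$ be a Gorenstein open subset over which the pullback of rational forms defines a map $\rho:\pi^*\omega_Y\to\omega_Z$. Then for every Higgs complex $(E,f)$ on $Y_F$ supported over $U$,
$$\tau_Z(\pi^*E,\rho\circ\pi^*f;\underline\partial)=n\cdot\tau_Y(E,f;\underline\partial).$$
\end{lemma}

\begin{proof}
The complex $G=E^\vee\otimes E$ is supported over $U$. So a map defined only over $U$ induces a globally defined map after tensoring with $E$ or $G$; this is how $\rho\circ\pi^*f$ is to be understood. Let $\alpha=f[d]\circ\kappa_{\underline\partial}\in H^0(Y_F,G\otimes\omega_Y^\bullet)$. By Lemma~\ref{lem:KS}, the corresponding class on $Z_F$ is the image of $\alpha$ under the map
$$G\otimes\omega_Y^\bullet\longrightarrow G\otimes\pi_*\omega_Z^\bullet=\pi_*(\pi^*G\otimes\omega_Z^\bullet)$$
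induced by $\rho$. The map $\int_Z$ is the composite of $\int_Y$ with the Grothendieck trace $\pi_*\omega_Z^\bullet\to\omega_Y^\bullet$. The left side of the formula is therefore $\Tr_Y((1\otimes\gamma)\alpha)$, where $\gamma$ is the composite $\omega_Y^\bullet\to\pi_*\omega_Z^\bullet\to\omega_Y^\bullet$ over $U$. This is an endomorphism of a shifted line bundle on an integral scheme. It is multiplication by $n$ on the dense open subset where $Y$ is smooth and $\pi$ is finite \'etale, hence everywhere.
\end{proof}

\begin{notation}[The generic fibre of the kernel]\label{not:generic}
Let $F$ be a finite separable extension of $k(X)$, and $x\in X(F)$ be the tautological point. It is a smooth rational point of $X_F$, with tangent space $\Der_k(F)$. Its structure sheaf $\OO_x$ is perfect, hence so is
$$E=\Phi_F(\OO_x)=K|_{\Spec F\times Y}.$$
By Lemma~\ref{lem:local}, $E$ is supported over the Gorenstein locus of $Y$. A form $\eta\in\Omega^d_{F/k}=x^*\omega_X$ defines a map $\eta:\OO_x\to\OO_x\otimes\omega_X$. We put
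$$f_\eta:E\xrightarrow{\ 1\otimes\eta\ }E\otimes_Fx^*\omega_X\xrightarrow{\ \theta\ }E\otimes\omega_Y.$$
Thus $(E,f_\eta)$ is a Higgs complex on $Y_F$, and $f_\eta$ is $F$-linear in $\eta$.
\end{notation}

\begin{proposition}[Trace formula]\label{prop:trace}
In Notation~\ref{not:generic}, there is a constant $c\in k^\times$ such that
$$\tau_Y(E,f_\eta;\underline\partial)=c\cdot\eta(\partial_1,\dots,\partial_d)$$
for all $\eta\in\Omega^d_{F/k}$ and all $\underline\partial\in\Der_k(F)^d$.
\end{proposition}

It is essential for the applications that $c$ belongs to $k$, and not only to $F$.

\begin{proof}
The isomorphism $\theta$ induces natural isomorphisms $\theta_P:\Phi_F(P\otimes\omega_X^\bullet)\to\Phi_F(P)\otimes\omega_Y^\bullet$. For $P\in\Perf(X_F)$ and $\alpha:P\to P\otimes\omega_X^\bullet$, put
$$T(\alpha)=\Tr_Y(\theta_P\circ\Phi_F(\alpha)).$$
By naturality, $T$ satisfies the identity (\ref{eq:cyclic}).

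For $P=\OO_{X_F}$, the functional $T$ is the base change of a $k$-linear functional on the line $H^0(X,\omega_X^\bullet)$. This functional is nonzero, by Serre duality for the nonzero perfect complex $\Phi(\OO_X)$. So there is $c_0\in k^\times$ such that $T=c_0\Tr_X$ for $P=\OO_{X_F}$.

Now take $P=\OO_x$, and let $u:\OO_{X_F}\to\OO_x$ be the quotient map. The Koszul resolution at the smooth point $x$ shows that
$$u\otimes1:\Ext^d(\OO_x,\omega_X)\longrightarrow\Ext^d(\OO_x,\OO_x\otimes\omega_X)$$
is bijective. Every $\alpha:\OO_x\to\OO_x\otimes\omega_X^\bullet$ is thus of the form $(u\otimes1)\circ\beta$, and
$$T(\alpha)=T(\beta\circ u)=c_0\Tr_X(\beta\circ u)=c_0\Tr_X(\alpha).$$

Apply this to $\alpha=\eta[d]\circ\kappa_{\underline\partial}$. By Lemma~\ref{lem:KS}, we have $T(\alpha)=\pm\tau_Y(E,f_\eta;\underline\partial)$. It remains to compute $\Tr_X(\alpha)$. The sheaf $s^*\OO_x$ is the structure sheaf of the $F[\varepsilon]$-point $x+\varepsilon\partial$, so $\kappa_\partial\in\Ext^1(\OO_x,\OO_x)=\Der_k(F)$ is the tangent vector $\pm\partial$. The algebra $\Ext^*(\OO_x,\OO_x)$ is the exterior algebra of the tangent space, and under this identification the Serre trace
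$$\Ext^d(\OO_x,\OO_x\otimes\omega_X)=\textstyle\bigwedge^d\Der_k(F)\otimes_F\Omega^d_{F/k}\longrightarrow F$$
is the evaluation pairing up to sign. Indeed, this is the normalisation of the residue at a smooth rational point. Hence $\Tr_X(\alpha)=\pm\eta(\partial_1,\dots,\partial_d)$. All signs depend only on $d$ and on conventions, so $c=\pm c_0$ works.
\end{proof}

\section{Eigenvalues and integrality}

In this section, we bound the poles of the trace of a Higgs complex in terms of its eigenvalues (Proposition~\ref{prop:integral}), and we estimate the eigenvalues of $f_\eta$ (Proposition~\ref{prop:eigen}).

\subsection{Extension over a discrete valuation ring}

In this subsection, we extend Higgs complexes with integral eigenvalues across a discrete valuation.

\begin{definition}[Eigenvalues]
Let $(E,f)$ be a Higgs complex on $Z_F$, let $L/F$ be an algebraically closed field, and let $z\in Z(L)$. An \emph{eigenvalue} of $f$ at $z$ is an element $\xi\in z^*\omega_Z$ such that
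$$z^*f-\xi:z^*E\longrightarrow z^*E\otimes z^*\omega_Z$$
is not an isomorphism. There are none if $z^*E=0$. Otherwise $z^*\omega_Z$ is a line, and after trivialising it these are the usual eigenvalues of $f$ on the finite-dimensional vector space $H^*(z^*E)$.
\end{definition}

In the situation of Lemma~\ref{lem:pullback}, the eigenvalues of $\rho\circ\pi^*f$ at $z$ are the elements $\rho(\xi)$, where $\xi$ is an eigenvalue of $f$ at $\pi(z)$.

\begin{definition}[Integral Higgs complexes]
Let $Z$ be a smooth proper variety, and $V\supseteq k$ be a discrete valuation ring with fraction field $F$. A Higgs complex $(E,f)$ on $Z_F$ is \emph{$V$-integral} if the following holds. For every geometric valuation ring $R$ dominating $V$, with fraction field $L$, and every $z\in Z(L)$, the eigenvalues of $f$ at $z$ belong to the lattice $z_R^*\omega_Z\subseteq z^*\omega_Z$.
\end{definition}

\begin{lemma}\label{lem:extension}
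Let $Z$ be a smooth proper variety, and $(E,f)$ be a $V$-integral Higgs complex on $Z_F$. Then there exist $\mathcal{E}\in\Perf(Z_V)$ and a map $\widetilde f:\mathcal{E}\to\mathcal{E}\otimes\omega_Z$ whose restriction to $Z_F$ is isomorphic to $(E,f)$.
\end{lemma}

\begin{proof}
Let $a:T\to Z$ be the total space of $\omega_Z$, and $\lambda\in H^0(T,a^*\omega_Z)$ be the tautological section. On $T_F$, consider the perfect complex
$$G=\operatorname{cone}\big(a^*f-\lambda:a^*(E\otimes\omega_Z^{-1})\longrightarrow a^*E\big).$$
The geometric points of its support $\Sigma$ are the pairs $(z,\xi)$ such that $\xi$ is an eigenvalue of $f$ at $z$.

We first recover $(E,f)$ from $G$. After applying $a_*$, the map $a^*f-\lambda$ induces on cohomology sheaves the maps
$$f-\lambda:\bigoplus_{n\geq0}\mathcal{H}^i(E)\otimes\omega_Z^{-n-1}\longrightarrow\bigoplus_{n\geq0}\mathcal{H}^i(E)\otimes\omega_Z^{-n}.$$
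Looking at the term of highest degree in $\lambda$, we see that each of these maps is injective, and that its image is a complement to the summand $\mathcal{H}^i(E)$. So the map $E\to a_*G$ adjoint to $a^*E\to G$ is an isomorphism. It identifies $f$ with multiplication by $\lambda$, because the composite of $a^*f-\lambda$ with $a^*E\to G$ is zero. In particular $a_*G$ has coherent cohomology, and therefore $\Sigma$ is finite over $Z_F$.

Next, let $\overline T\to Z$ be the $\PP^1$-bundle compactifying $T$, and $\overline\Sigma$ be the closure of $\Sigma$ in $\overline T_V$. We claim that $\overline\Sigma\subseteq T_V$. Suppose that $b\in\overline\Sigma$ lies at infinity. As $\Sigma$ is closed in $\overline T_F$, the point $b$ lies over the closed point of $V$. It is a specialisation of a point of $\Sigma$. So there are a geometric valuation ring $R$ and a map $\Spec R\to\overline T_V$ sending the generic point into $\Sigma$ and the closed point to $b$. Then $R$ dominates $V$, and the generic point gives an eigenvalue $\xi\notin z_R^*\omega_Z$. This contradicts integrality, and proves the claim. Being proper and affine over $Z_V$, the set $\overline\Sigma$ is finite over $Z_V$.

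A bounded coherent complex with cohomology supported on a closed subset is the pushforward of a bounded complex of coherent sheaves on some thickening of this subset \cite[Lemma~7.40]{Rou08}. So we may represent $G$ by a bounded complex of coherent sheaves $G^i$ supported on $\Sigma$. Regard these as quasi-coherent sheaves on $T_V$. By increasing induction on $i$, choose coherent subsheaves $\mathcal{G}^i\subseteq G^i$ with generic fibre $G^i$, such that $\mathcal{G}^i$ contains the image of $\mathcal{G}^{i-1}$. The resulting complex $\mathcal{G}$ is supported on $\overline\Sigma$. Hence $\mathcal{E}=a_*\mathcal{G}$ is a bounded coherent complex on the regular scheme $Z_V$, and is thus perfect. We take for $\widetilde f$ the multiplication by $\lambda$.
\end{proof}

\begin{proposition}[Integrality of traces]\label{prop:integral}
Let $Z$ be a smooth proper variety of dimension $d$, and $(E,f)$ be a $V$-integral Higgs complex on $Z_F$. Then $\tau_Z(E,f;\underline\partial)\in V$ for every $\underline\partial\in\Der_k(V)^d$.
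\end{proposition}

\begin{proof}
Choose $(\mathcal{E},\widetilde f)$ as in Lemma~\ref{lem:extension}. The class $\widetilde f[d]\circ\kappa_{\underline\partial}\in\Ext^d(\mathcal{E},\mathcal{E}\otimes\omega_Z)$ has a trace in
$$H^d(Z_V,\omega_Z)=V\otimes_kH^d(Z,\omega_Z)=V.$$
By Lemma~\ref{lem:KS}, the image of this trace in $F$ is $\tau_Z(E,f;\underline\partial)$.
\end{proof}

\subsection{Eigenvalues on the support of the kernel}

In this subsection, we return to Notation~\ref{not:generic} and compare the size of $\eta$ with that of the eigenvalues of~$f_\eta$.

Let $R$ be a geometric valuation ring whose fraction field $L$ contains $F$. Regard $x$ as a point of $X(L)$, and let $y\in Y(L)$ be such that $y^*E\neq0$. Then $x^*\omega_X$ and $y^*\omega_Y$ are lines over $L$. We denote by
$$\Lambda_x\subseteq x^*\omega_X\qquad\text{and}\qquad\Lambda_y\subseteq y^*\omega_Y$$
the images of $H^0(x_R^*\omega_X)$ and $H^0(y_R^*\omega_Y)$. They are finitely generated and torsionfree over $R$, hence free of rank one. Note that the centre of $(x,y)$ belongs to the closed set $\Supp K$.

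\begin{proposition}\label{prop:eigen}
Assume that $Y$ is Cohen--Macaulay at the centre of $y$. Let $\eta\in\Omega^d_{F/k}$, and let $\xi$ be an eigenvalue of $f_\eta$ at $y$.
\begin{enumerate}
\item If $\eta\in\Lambda_x$, then $\xi\in\Lambda_y$. If $\eta$ generates $\Lambda_x$, then $\xi$ generates $\Lambda_y$.
\item If $X$ and $Y$ are Gorenstein, then $\ord_x(\sigma)=\ord_y(\sigma')$ for all $m\in\Z$ and $\sigma\in H^0(X,\omega_X^{\otimes m})$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose generators of $\Lambda_x$ and $\Lambda_y$. They trivialise $x^*\omega_X$ and $y^*\omega_Y$, so that $\theta$ induces an automorphism $\Theta$ of the nonzero finite-dimensional vector space $H=H^*(y^*E)$. We claim that the eigenvalues of $\Theta$ are units of $R$.

By Lemma~\ref{lem:local}, $X$ is Cohen--Macaulay at the centre of $x$. Put $K_R=(x_R,y_R)^*K$. The pullback of $\theta[-d]$ is then an isomorphism $K_R\otimes x_R^*\omega_X\cong K_R\otimes y_R^*\omega_Y$. Lift the generator of $\Lambda_x$ to a map $R\to x_R^*\omega_X$. The complex $y_R^*\omega_Y$ lies in degrees at most zero, so it maps to its $H^0$, and thence to $\Lambda_y\cong R$. We obtain an endomorphism
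$$K_R\longrightarrow K_R\otimes x_R^*\omega_X\xrightarrow{\ \theta\ }K_R\otimes y_R^*\omega_Y\longrightarrow K_R,$$
which induces $\Theta$ on $H=H^*(K_R)\otimes_RL$.

The complex $K_R$ is represented by a bounded above complex of finite free $R$-modules. As valuation rings are coherent, each of its cohomology modules is finitely generated. Only finitely many of them have nonzero image in $H$. So the image of $H^*(K_R)$ is a finitely generated $R$-submodule which spans $H$ and is stable under $\Theta$. The eigenvalues of $\Theta$ are thus integral over $R$, and belong to $R$. The same argument for $\theta^{-1}$ shows that their inverses belong to $R$. This proves the claim.

In our trivialisations, $f_\eta$ acts on $H$ as $\eta\Theta$, which gives (1). For (2), the sections $\sigma$ and $\sigma'$ become scalars $b,b'\in R$. Construction~\ref{con:pluri} gives $b\,\Theta^m=b'$ on $H$. Evaluating on an eigenvector shows that $b'$ is a unit multiple of $b$.
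\end{proof}

\section{Singularities of Fourier--Mukai partners}

In this section, we prove the results stated in the introduction.

\subsection{Rational singularities}

In this subsection, we prove the local form of Theorem~\ref{thm:A}. Recall that a variety $W$ is \emph{pseudo-rational} \cite{LT81} if it is normal and Cohen--Macaulay, and if for every proper birational morphism $\mu:W'\to W$ with $W'$ normal, the inclusion $R^0\mu_*\omega_{W'}\subseteq\omega_W$ is an equality. In characteristic zero, this is equivalent to having rational singularities, by Kempf's criterion \cite[Theorem~5.10 and Lemma~5.12]{KM98}.

\begin{theorem}\label{thm:local}
Assume that there is a birational morphism $\pi:Z\to Y$ from a smooth proper variety. Let $Y_0\subseteq Y$ be a Cohen--Macaulay open subset over which $R^0\pi_*\omega_Z=\omega_Y$. Then the open subset
$$X_0=X\setminus p\big(\Supp K\cap q^{-1}(Y\setminus Y_0)\big)$$
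of $X$ is pseudo-rational.
\end{theorem}

\begin{proof}
We may assume that $X_0$ is nonempty. It is Cohen--Macaulay by Lemma~\ref{lem:local}. Use Notation~\ref{not:generic} with $F=k(X)$. The complex $E$ is supported over the Gorenstein locus of $Y_0$. By assumption, local sections of $\omega_Y$ on $Y_0$ pull back to regular forms on $Z$. We denote this pullback by $\rho$. In particular, Lemma~\ref{lem:pullback} applies.

Let $\mu:X'\to X_0$ be proper and birational, with $X'$ normal. Let $\eta$ be a section of $\omega_X$ on an open subset $U\subseteq X_0$, and let $V\subseteq F$ be the local ring of a prime divisor of $\mu^{-1}(U)$. We prove that $\eta$ has no pole along this divisor.

We first check that $(\pi^*E,\rho\circ\pi^*f_\eta)$ is $V$-integral. Let $R$ be a geometric valuation ring dominating $V$, with fraction field $L$. Let $z\in Z(L)$ and $y=\pi(z)$, with $y^*E\neq0$. The centre of $x$ lies in $U$, so $\eta\in\Lambda_x$. The centre of $(x,y)$ lies in $\Supp K$, so the centre of $y$ lies in $Y_0$ by definition of $X_0$. By Proposition~\ref{prop:eigen}\,(1), every eigenvalue $\xi$ of $f_\eta$ at $y$ belongs to $\Lambda_y$. That is, $\xi$ is an $R$-linear combination of values of local sections of $\omega_Y$ at the centre of $y$. These sections are regular on $Z$, so $\rho(\xi)\in z_R^*\omega_Z$, as required.

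As $k$ is perfect, $V$ is essentially smooth over $k$. Let $\underline\partial$ be a basis of the free $V$-module $\Der_k(V)$. Proposition~\ref{prop:trace}, Lemma~\ref{lem:pullback} and Proposition~\ref{prop:integral} give
$$c\cdot\eta(\partial_1,\dots,\partial_d)=\tau_Y(E,f_\eta;\underline\partial)=\tau_Z(\pi^*E,\rho\circ\pi^*f_\eta;\underline\partial)\in V,$$
with $c\in k^\times$. Hence $\eta\in\Omega^d_{V/k}$. As $\omega_{X'}$ is reflexive, this proves that $R^0\mu_*\omega_{X'}=\omega_{X_0}$.

Finally, take for $\mu$ the normalisation. The equality just proved shows that $\omega_{X_0}$ is stable under multiplication by $\mu_*\OO_{X'}$. As $X_0$ is Cohen--Macaulay, the endomorphism sheaf of $\omega_{X_0}$ is $\OO_{X_0}$. So $\mu_*\OO_{X'}=\OO_{X_0}$, and $X_0$ is normal.
\end{proof}

\begin{corollary}[Rational singularities]\label{cor:rational}
Assume that $k$ has characteristic zero. Then $X$ has rational singularities if and only if $Y$ does.
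\end{corollary}

\begin{proof}
If $Y$ has rational singularities, apply Theorem~\ref{thm:local} to a resolution of $Y$, with $Y_0=Y$. Then $X_0=X$. The converse follows by exchanging $X$ and $Y$.
\end{proof}

\begin{corollary}[Canonical and klt singularities]\label{cor:klt}
Assume that $k$ has characteristic zero, and that $Y$ is Gorenstein away from finitely many points. If $Y$ is canonical (resp.\ klt), then so is $X$.
\end{corollary}

\begin{proof}
Klt singularities are rational, and Gorenstein rational singularities are canonical \cite[Theorem~5.22 and Corollary~5.24]{KM98}. By Corollary~\ref{cor:rational}, the variety $X$ is therefore normal, and canonical on its Gorenstein locus.

Let $x_0\in X$ be a closed point which is not Gorenstein, and put $M=\Phi(k(x_0))$. This is a derived fibre of $K$, so it has coherent cohomology sheaves. Its support is finite by Lemma~\ref{lem:local}. It is bounded, because $R\Gamma(Y,M)=R\Hom(\Phi^{-1}\OO_Y,k(x_0))$ is bounded. Moreover $\Hom(M,M)=k$ and $\Ext^{<0}(M,M)=0$. The first condition shows that $M$ is supported at a single point $y_0$. There is a nonzero map from the highest cohomology sheaf of $M$ to the lowest one which factors through $k(y_0)$. The second condition thus forces $M$ to lie in a single degree, and the first then gives $M\cong k(y_0)[n]$ for some $n$ (compare \cite[Lemma~4.5]{Huy06}).

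Taking closures under extensions, $\Phi[-n]$ identifies the categories of finite length modules over $\OO_{X,x_0}$ and over $\OO_{Y,y_0}$. The centres of these categories are the completed local rings, which are thus isomorphic $k$-algebras. By Artin approximation \cite[Corollary~2.6]{Art69}, the points $x_0$ and $y_0$ have a common \'etale neighbourhood. So $X$ is canonical (resp.\ klt) at $x_0$.
\end{proof}

Canonical singularities are Gorenstein in codimension two, so the finiteness assumption holds for every canonical threefold. This completes the proof of Corollary~\ref{cor:B}.

\subsection{Log canonical thresholds}\label{subsec:pairs}

In this subsection, we compare the singularities of pairs. We assume that $k$ has characteristic zero and that one of $X$ and $Y$ is canonical and Gorenstein. Then both are, by Lemma~\ref{lem:local} and Corollary~\ref{cor:klt}.

For a prime divisor $D$ over $X$, let $A_X(D)$ be its log discrepancy. Thus $A_X(D)-1$ is the order along $D$, as a differential form, of a local generator of $\omega_X$. Given a $\Q$-Cartier $\Q$-divisor $\Delta$, not necessarily effective, we say that $(X,\Delta)$ is \emph{klt} (resp.\ \emph{log canonical}) if $A_X(D)-\ord_D(\Delta)$ is positive (resp.\ nonnegative) for every $D$.

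\begin{lemma}\label{lem:cover}
If $(Y,\Delta')$ is klt, then there are a smooth projective variety $Z$ and a generically finite surjective morphism $\pi:Z\to Y$ such that the divisor $K_{Z/Y}$ of the pullback map $\rho:\pi^*\omega_Y\to\omega_Z$ satisfies $K_{Z/Y}\geq\pi^*\Delta'$.
\end{lemma}

\begin{proof}
Let $\pi_0:Z_0\to Y$ be a log resolution with $Z_0$ projective, and write $\pi_0^*\Delta'-K_{Z_0/Y}=\sum_jb_jB_j$. The divisor $\sum_jB_j$ has simple normal crossings, and $b_j<1$. Choose $N\geq1$ with $b_j\leq1-1/N$ for all $j$. By Kawamata's covering lemma \cite[Proposition~4.1.12]{Laz04}, there is a finite surjective morphism $g:Z\to Z_0$ from a smooth variety such that $g^*B_j=NB_j'$ with $B_j'$ reduced. Then
$$K_{Z/Z_0}\geq(N-1)\sum_jB_j'\geq g^*\sum_jb_jB_j,$$
and $\pi=\pi_0\circ g$ has the required property.
\end{proof}

\begin{theorem}[Singularities of pairs]\label{thm:pairs}
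For $1\leq i\leq r$, let $m_i\in\Z$, $c_i\in\Q$, and let $\sigma_i\in H^0(X,\omega_X^{\otimes m_i})$ be nonzero. Put $\Delta=\sum_ic_i\dv\sigma_i$ and $\Delta'=\sum_ic_i\dv\sigma_i'$. Then $(X,\Delta)$ is klt (resp.\ log canonical) if and only if $(Y,\Delta')$ is klt (resp.\ log canonical).
\end{theorem}

\begin{proof}
As $A_X(D)>0$ for every $D$, the pair $(X,\Delta)$ is log canonical if and only if $(X,e\Delta)$ is klt for all rational $e\in[0,1)$, and similarly on $Y$. By symmetry, it thus suffices to assume that $(Y,\Delta')$ is klt and to prove that $(X,\Delta)$ is klt. Choose $\pi:Z\to Y$ as in Lemma~\ref{lem:cover}.

Let $D$ be a prime divisor over $X$, with local ring $V_0$ and uniformiser $\varpi_0$. Put $h=\ord_D(\Delta)\in\Q$, and let $\eta_0$ be a generator of $\omega_X$ at the centre of $D$. Choose $N\geq1$ with $Nh\in\Z$, and put
$$V=V_0[\varpi]/(\varpi^N-\varpi_0),\qquad F=\operatorname{Frac}(V),\qquad\eta=\varpi^{-Nh}\eta_0\in\Omega^d_{F/k}.$$
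The ring $V$ is a discrete valuation ring, essentially smooth over $k$. We use Notation~\ref{not:generic} for this field $F$.

We claim that $(\pi^*E,\rho\circ\pi^*f_\eta)$ is $V$-integral. Let $R$ be a geometric valuation ring dominating $V$, with fraction field $L$ and valuation $w$. Its value group is divisible. Let $z\in Z(L)$ and $y=\pi(z)$, with $y^*E\neq0$. The form $\eta_0$ generates $\Lambda_x$. By Proposition~\ref{prop:eigen}\,(1), every eigenvalue at $z$ is of the form $\varpi^{-Nh}\rho(\xi)$, where $\xi$ generates $y_R^*\omega_Y$. Its valuation, relative to the lattice $z_R^*\omega_Z$, is therefore
$$\ord_z(\rho)-h\,w(\varpi_0).$$
By Proposition~\ref{prop:eigen}\,(2), we have $\ord_y(\sigma_i')=\ord_x(\sigma_i)=\ord_D(\dv\sigma_i)\,w(\varpi_0)$. In particular these orders are finite. The inequality $K_{Z/Y}\geq\pi^*\Delta'$ then gives
$$\ord_z(\rho)\geq\sum_ic_i\ord_y(\sigma_i')=h\,w(\varpi_0),$$
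which proves the claim.

Let $\underline\partial$ be a basis of $\Der_k(V)$. Proposition~\ref{prop:trace}, Lemma~\ref{lem:pullback} and Proposition~\ref{prop:integral} give $c\deg(\pi)\,\eta(\partial_1,\dots,\partial_d)\in V$. As $c\deg(\pi)\in k^\times$, we conclude that $\eta\in\Omega^d_{V/k}$. Since $d\varpi_0=N\varpi^{N-1}d\varpi$, the order of $\eta_0$ in $\Omega^d_{V/k}$ is $N(A_X(D)-1)+(N-1)$. Hence
$$NA_X(D)-1-Nh\geq0,$$
and $A_X(D)>h$.
\end{proof}

We say that $X$ is \emph{of Calabi--Yau type} (resp.\ \emph{of klt Calabi--Yau type}) if there is an effective $\Q$-divisor $\Delta\sim_{\Q}-K_X$ such that $(X,\Delta)$ is log canonical (resp.\ klt).

\begin{corollary}\label{cor:lct}
For every $m\in\Z$ and every nonzero $\sigma\in H^0(X,\omega_X^{\otimes m})$, we have $\operatorname{lct}(X,\dv\sigma)=\operatorname{lct}(Y,\dv\sigma')$. Moreover, $X$ is of Calabi--Yau type (resp.\ of klt Calabi--Yau type) if and only if $Y$ is.
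\end{corollary}

\begin{proof}
For the first statement, apply Theorem~\ref{thm:pairs} to the rational multiples of $\dv\sigma$. For the second, note that the effective $\Q$-divisors $\Delta\sim_{\Q}-K_X$ are exactly the divisors $\frac1n\dv\sigma$ with $n\geq1$ and $0\neq\sigma\in H^0(X,\omega_X^{\otimes-n})$.
\end{proof}

\subsection{Failure of the invariance of normality}

In this subsection, we construct the surfaces of Theorem~\ref{thm:C}. The field $k$ has characteristic zero.

\begin{construction}\label{con:surfaces}
On $\PP^3$, with coordinates $x_0,\dots,x_3$, consider the map
$$M=\begin{pmatrix}x_1&x_2\\x_2^2&x_1^2+x_3^2\end{pmatrix}:\OO^{\oplus2}\longrightarrow\OO(1)\oplus\OO(2).$$
Its determinant $x_1^3+x_1x_3^2-x_2^3$ defines the cone $C\subseteq\PP^3$ over a smooth plane cubic. The matrix $M$ vanishes at the vertex $v$, and has rank one on $C^\circ=C\setminus\{v\}$. Let $X$ be the scheme of lines in the fibres of $\OO(-1)\oplus\OO(-2)$ that are killed by the transpose of $M$. Let $Y$ be the scheme of lines in the fibres of $\OO^{\oplus2}$ that are killed by $M$. Over the chart $x_0=1$, they are the following subschemes of $\mathbb{A}^3\times\PP^1$:
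\begin{align*}
X:&\quad s_0x_1+s_1x_2^2=0,\qquad s_0x_2+s_1(x_1^2+x_3^2)=0,\\
Y:&\quad s_0x_1+s_1x_2=0,\qquad s_0x_2^2+s_1(x_1^2+x_3^2)=0.
\end{align*}
\end{construction}

\begin{theorem}\label{thm:normal}
The schemes $X$ and $Y$ of Construction~\ref{con:surfaces} are integral projective Gorenstein surfaces, and are Fourier--Mukai partners. The surface $X$ is normal, and $Y$ is singular along a curve.
\end{theorem}

\begin{proof}
Let $W$ be $X$ or $Y$. The projection $g:W\to C$ is an isomorphism over $C^\circ$, and its fibre over $v$ is $\PP^1$. As $W$ is cut out locally by two equations in a smooth fourfold, it is an irreducible local complete intersection surface. It is generically reduced, hence integral.

Along the fibre over $v$, the equations of $X$ have differentials $s_0\,dx_1$ and $s_0\,dx_2$. So $X$ is smooth away from the point $s_0=0$ of this fibre, and is normal by Serre's criterion. The second equation of $Y$ vanishes to order two along this fibre, so $Y$ is singular along it.

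Let $\OO_W(-1)$ be the tautological line bundle. Locally on $\PP^3$, the sheaf $\OO_W$ has the Koszul resolution $\OO(-2)\to\OO(-1)^{\oplus2}\to\OO$ on the ambient $\PP^1$-bundle. It follows that for $j\in\{-1,0,1\}$, the derived pushforward of $\OO_W(j)$ to $\PP^3$ is locally a complex of vector bundles in degrees $-1$ and $0$. This complex is supported on $C$, so its differential is injective. Hence $g_*\OO_W(j)$ is a maximal Cohen--Macaulay sheaf on $C$, placed in degree zero.

Now put
$$T_X=\OO_X\oplus\OO_X(1),\qquad T_Y=\OO_Y\oplus\big(\OO_Y(-1)\otimes g^*\OO_C(3)\big).$$
Over each affine open subset of $C$, the bundle $T_W$ generates the derived category of $W$, because two consecutive twists generate that of a $\PP^1$-bundle. By the previous paragraph, $\mathcal{A}_W=g_*\mathcal{E}nd(T_W)$ is a sheaf of algebras, placed in degree zero and maximal Cohen--Macaulay over $C$. So $T_W$ is a relative tilting bundle, and it induces an equivalence between $\D(W)$ and the derived category of $\mathcal{A}_W$-modules with quasi-coherent cohomology; see \cite[Section~3.3]{VdB04}.

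Over $C^\circ$, we have $\OO_Y(-1)=\ker M$ and $\OO_X(1)=\operatorname{coker}M$. Taking determinants gives $\operatorname{coker}M\cong\ker M\otimes\OO_C(3)$ on $C^\circ$. So $T_X$ and $T_Y$ are isomorphic over $C^\circ$, and hence so are the algebras $\mathcal{A}_X$ and $\mathcal{A}_Y$. Both algebras have depth two at $v$, so this isomorphism extends to $C$. We obtain an equivalence $\D(X)\simeq\D(Y)$, which restricts to an equivalence $\Perf(X)\simeq\Perf(Y)$ on compact objects.
\end{proof}

\end{document}
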